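# Last Passage Percolation in a Toda Environment and the Directed Landscape

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider last passage percolation with independent Bernoulli weights whose two-dimensional array of parameters solves the discrete Toda equation. Equivalently, this is a corner growth model with site- and time-dependent growth probabilities. The initial data are bounded but otherwise arbitrary: no periodicity, smoothness, ergodicity or smallness is assumed. We prove that, in explicit coordinates built from a Weyl solution, the passage times converge to the directed landscape. For every bounded ergodic initial condition we express the limit shape through the density of states and obtain quenched Tracy–Widom fluctuations. By duality, the arctic boundary of the Aztec diamond with layered disorder of McCoy–Wu type converges to the Airy process. The main step is a steepest descent analysis for products of non-commuting transfer matrices, in which subharmonicity takes the place of a spectral curve.

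## 1. Introduction

Johansson [Joh00] identified the passage time of geometric last passage percolation (LPP) with the extreme particle of the Meixner ensemble, and deduced its Tracy–Widom fluctuations. The full scaling limit of this model is now known [DV21]. It is the directed landscape [DOV22], whose marginals form the KPZ fixed point [MQR21].

Exact solvability survives when parameters are attached to rows, columns or time steps; see [GTW02, BP08, KPS19, BLSZ22, As23]. Most recently, Byun, Jung and Simm [BJS26] related exponentially varying row and column parameters to the $q$-deformed Jacobi unitary ensemble, and obtained the limit shape and the one-point fluctuations. In the asymptotic results of this kind, the parameters enter through commuting scalar factors. The passage time to a given corner does not even depend, in law, on the order of the rows. For general heterogeneous media there are laws of large numbers [RT08, BGS26], but very little is known about fluctuations. The search in [BJS26] for dual descriptions of inhomogeneous LPP thus leads to the following question.

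> *Can KPZ universality be established in a microscopically disordered medium whose inhomogeneities do not commute?*

We answer this for a class of media with two arbitrary bounded sequences as parameters. One may prescribe the growth probability at every site at time zero. The later probabilities are then determined by Hirota's discrete Toda equation [Hi77]. Our principal result, Theorem 2.1, gives convergence to the directed landscape in these environments. The centring, the space coordinate and the time coordinate are the first three derivatives of a single function of a spectral parameter.

The dual object is an ordered product of $2\times2$ matrices. Transition probabilities are Fredholm determinants formed from its Laurent coefficients (Proposition 4.3). For periodic weights, such products can be analysed on a compact spectral curve, as in [BB23]; see also [BdT24]. For general weights there is no fixed curve, and the steepest descent contours run into a spectrum about which nothing is assumed. We show that the logarithm of the norm of the product, which is subharmonic, has exactly enough Riesz mass to force a single sign change in the spectral measure of the action (Proposition 5.2). This determines the contours and lets them cross the spectrum.

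Several ingredients come from earlier work. The link between corner growth and the Aztec diamond is due to Jockusch, Propp and Shor [JPS98]. For growth from a single corner, a determinantal structure is implicit in Propp's weighted shuffling [Pr01], which Chhita and Duits [CD22] interpreted as matrix refactorisation. The three-term recurrence below is that of Laurent biorthogonal polynomials, related to tilings in [Ka13]. We verify our determinant by the Kolmogorov equation, following the idea of [NQR20a]. Subharmonicity of Lyapunov exponents is a classical tool [CS83]. The last step, from the KPZ fixed point to the landscape, uses the characterisation of Dauvergne and Zhang [DZ24].

Section 2 states the results for LPP, and Section 3 those for the Aztec diamond. Section 4 proves the exact formulas, Section 5 contains the potential theory, and Section 6 completes the proofs.

## 2. Last passage percolation in a Toda environment

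### 2.1. The model

A *Toda environment* is a pair of positive arrays $A,C$ on $\mathbb Z^2$ satisfying

$$
\begin{aligned}
A(x+1,t+1)+C(x,t+1)&=A(x+1,t)+C(x+1,t),\\
A(x+1,t+1)\,C(x,t)&=A(x,t)\,C(x,t+1).
\end{aligned}\tag{2.1}
$$

These equations determine row $t+1$ from row $t$. They are invariant under the reversal $(A,C)(x,t)\mapsto(A(1-x,-t),C(-x,-t))$. Hence any two positive sequences at $t=0$ extend uniquely to a Toda environment. We call it *$\kappa$-bounded* if $A(x,0),C(x,0)\in[\kappa^{-1},\kappa]$ for all $x$.

Set $p=C/(A+C)$ and $q=1-p$. Any profile $p(\cdot,0)$ bounded away from $0$ and $1$ can be obtained in this way, and (2.1) gives Hirota's equation

$$
\frac{p(x,t+1)\,p(x,t-1)}{q(x,t+1)\,q(x,t-1)}=\frac{p(x,t)^2}{q(x+1,t)\,q(x-1,t)}.\tag{2.2}
$$

Let $\omega(x,t)$ be independent, equal to $-1$ with probability $p(x,t)$ and to $+1$ otherwise. Consider paths with steps $(0,1)$ and $(\pm1,1)$. The vertical step starting at $(x,t)$ has weight $\omega(x,t)$, and diagonal steps have weight zero. For $z_i=(x_i,t_i)$ with $|x_2-x_1|\le t_2-t_1$, the *passage time* $G(z_1,z_2)$ is the largest weight of a path from $z_1$ to $z_2$. Throughout, $\mathbb P$ refers to $\omega$, with the environment held fixed.

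**Remark 1** (Corner growth and the $q$-JUE). The same variables drive a growing set $\mathcal Y(t)$ of cells $(i,j)\in\mathbb Z^2$. A missing cell is added between times $t$ and $t+1$ if $(i-1,j),(i,j-1)\in\mathcal Y(t)$ and $\omega(i-j,t)=-1$. This is TASEP with parallel update and jump probability $p(x,t)$ across bond $x$. Its height function is given by $G$; see (4.7).

If $p$ does not depend on $t$, the waiting times of the cells are independent and geometric with parameters $q(i-j)$. The time-independent solutions of (2.2) are $q(x)=cr^x$, on the range where this is less than one. After reversing the order of one family of parameters, which preserves the law of the passage time, these are the weights of [BJS26]. Thus the $q$-JUE corresponds to the static solutions of (2.2).

### 2.2. Arbitrary bounded environments

For $w\in\mathbb C\setminus(-\infty,0]$, define the continued fraction $\rho$ by

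$$
\rho(x,t)=\frac1{w+A(x,t)+wC(x-1,t)\rho(x-1,t)}.\tag{2.3}
$$

Define $\psi$ by $\psi(0,0)=1$ and

$$
\frac{\psi(x+1,t)}{\psi(x,t)}=\frac1{\rho(x+1,t)},\qquad \frac{\psi(x,t+1)}{\psi(x,t)}=1+C(x,t)\rho(x,t).\tag{2.4}
$$

Lemma 4.2 shows that these definitions make sense. The *action* at $z=(x,t)$ is

$$
S(z;u)=\log\psi(z;e^u)+\tfrac12(t-x)u,\qquad |\operatorname{Im}u|<\pi,
$$

taken real for real $u$. Primes on $S$ denote derivatives in $u$. Given a base point $o_N\in\mathbb Z^2$ and $u_N\in\mathbb R$, put $S_N(z;u)=S(z;u)-S(o_N;u)$ and

$$
X_N(z)=\frac{S_N''(z;u_N)}{2N^{2/3}},\qquad T_N(z)=\frac{S_N'''(z;u_N)}{2N},
$$

$$
\mathcal L_N(z_1,z_2)=\frac{G(z_1,z_2)-2S'(z_2;u_N)+2S'(z_1;u_N)}{2N^{1/3}}.
$$

We write $\mathcal L$ for the directed landscape, normalised so that $\mathcal L(0,0;X,1)=\mathcal A_2(X)-X^2$, where $\mathcal A_2$ is the Airy process.

**Theorem 2.1 (Directed landscape limit).** *Fix $\kappa$ and an open interval $I$. For each $N$ take a $\kappa$-bounded Toda environment, a base point $o_N=O(N)$ and a number $u_N=O(1)$. For $(X,T)\in\mathbb R\times I$, let $z_N(X,T)=O(N)$ be lattice points whose time coordinate does not depend on $X$, such that*

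$$
X_N(z_N(X,T))\to X,\qquad T_N(z_N(X,T))\to T.
$$

*Then, in finite-dimensional distributions over $T_1<T_2$,*

$$
\mathcal L_N\big(z_N(X_1,T_1),z_N(X_2,T_2)\big)\longrightarrow\mathcal L(X_1,T_1;X_2,T_2).
$$

**Remark 2** (Choice of the points). By (4.3) below, each row contains a point with any prescribed value of $X_N$, up to $O(N^{-2/3})$, and this point is unique up to $O(1)$. Since $S$ has bounded increments, the points with $X_N=O(N^{-2/3})$ form a curve with bounded steps, the characteristic through $o_N$. Along it, $T_N$ has increments $O(1/N)$. So $I$ can be any interval swept out by $T_N$ in $O(N)$ steps.

For a single starting point, $u_N$ is selected by a minimisation.

**Corollary 2.2 (Tracy–Widom and Airy fluctuations).** *Take $\kappa$-bounded environments, $o_N=O(N)$ and $z_N=o_N+(x_N,N)$ with $|x_N|\le N$. Suppose that, for some $\varepsilon>0$,*

$$
g_N:=2\inf_{u\in\mathbb R}S_N'(z_N;u)\le N-|x_N|-\varepsilon N.\tag{2.5}
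$$

*For large $N$ the infimum is attained at some $u_N=O(1)$, the number $\chi_N=(S_N'''(z_N;u_N)/2)^{1/3}$ is of order $N^{1/3}$, and*

$$
\mathbb P\Big[\frac{G(o_N,z_N)-g_N}{2\chi_N}\le s\Big]\to F_{\rm TW}(s),
$$

*the GUE Tracy–Widom distribution. More generally, take finitely many points $z$ in the row of $z_N$ for which $S_N''(z;u_N)/(2\chi_N^2)$ have distinct limits $X$. Then jointly*

$$
\frac{G(o_N,z)-2S_N'(z;u_N)}{2\chi_N}\longrightarrow\mathcal A_2(X)-X^2 .
$$

Since $G(o_N,z_N)\le N-|x_N|$ always, condition (2.5) only keeps the centring away from its trivial bound.

**Remark 3** (Homogeneous case). For $A=C=1$ and $u=0$ one finds $S'=2^{-3/2}t$, $S''=2^{-5/2}x$ and $S'''=2^{-9/2}t$. This gives the centring $N/\sqrt2$ and the scales $2^{-5/6}N^{1/3}$ and $2^{-1/6}N^{2/3}$ of [Joh05].

### 2.3. Ergodic environments

Now let $(A_x,C_x)=(A,C)(x,0)$ be a $\kappa$-bounded stationary ergodic sequence, for example i.i.d. or quasi-periodic. Define $D_{-1}=0$, $D_0=1$ and

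$$
D_d(w)=(w+A_d)D_{d-1}(w)+wC_{d-1}D_{d-2}(w).
$$

The zeros of $\lambda\mapsto D_d(-\lambda)$ have a deterministic limiting distribution $\mathfrak n$, the *density of states*, with compact support in $(0,\infty)$. The associated Lyapunov exponent is

$$
\gamma(w)=\int\log|w+\lambda|\,\mathfrak n(d\lambda)-\tfrac12\log|w|-\tfrac12\mathbf E\log C_0 .
$$

**Theorem 2.3 (Limit shape and quenched fluctuations).** *There is a unique $v\in L^\infty(\mathfrak n)$ such that $\int v\,d\mathfrak n=0$ and, for $\mathfrak n$-almost every $\lambda$,*

$$
\gamma(-\lambda)v(\lambda)=\int\log|\lambda-\lambda'|\,v(\lambda')\,\mathfrak n(d\lambda')-\tfrac12\log\lambda+\mathrm{const}.\tag{2.6}
$$

*For $|\xi|\le1$ define*

$$
\ell(\xi)=1-\xi+2\inf_{w>0}\int\frac{w}{w+\lambda}\,\big(\xi-v(\lambda)\big)\,\mathfrak n(d\lambda).
$$

*Then $\ell(\xi)<1-|\xi|$ on an open interval $(\xi_-,\xi_+)$ containing $0$, and $\ell(\xi)=1-|\xi|$ elsewhere. For almost every environment the following hold, with $o_N=(0,0)$ or $o_N=(0,-N)$ and $z_N=o_N+(\lfloor\xi N\rfloor,N)$.*

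1. *For $|\xi|\le1$, we have $G(o_N,z_N)/N\to\ell(\xi)$ in probability.*
2. *For $\xi\in(\xi_-,\xi_+)$, we have $g_N/N\to\ell(\xi)$, so Corollary 2.2 applies. Moreover $\chi_N/N^{1/3}$ has a deterministic positive limit.*
3. *For every $u\in\mathbb R$, points as in Theorem 2.1 exist with $u_N=u$ and $I=\mathbb R$.*

**Remark 4** (Effective velocities). Equation (2.6) is the analogue for (2.1) of the effective velocity equation for soliton gases [El03]. For rigorous results on the continuous-time Toda lattice, see [Ag25, AN26]. We derive it directly in Section 5.

**Remark 5** (Scope). The centring depends on the environment, and we do not study its fluctuations. Arrays that do not solve (2.2), such as static i.i.d. site disorder, are not covered.

## 3. The Aztec diamond with layered weights

Domino tilings of the Aztec diamond of order $n$ correspond to families of $n$ vertex-disjoint paths; see e.g. [Joh05]. In suitable coordinates the paths run from $(k,n)$ to $(n,k)$, $0\le k<n$, and avoid $(n,n)$. We give the three possible steps the weights

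$$
(i,j+1)\to(i,j):\ 1,\qquad (i-1,j)\to(i,j):\ A_{i-j},\qquad (i-1,j)\to(i,j-1):\ C_{i-j}.
$$

The weights are constant on layers parallel to a diagonal of the diamond. Up to gauge, this includes the McCoy–Wu type disorder studied on the torus by Moulard and Toninelli [MT25]. It differs from the disorder of [BPZ25], which gives a Schur process, and from the Gamma disorder of [DVP25].

The path from $(0,n)$ to $(n,0)$ bounds the frozen region at the corner $(0,0)$. Let $\mathcal Y_n^{\rm Az}$ consist of the cells with $\min(i,j)\le0$, together with those $(i,j)$ for which this path avoids $\{(i',j'):i'<i,\ j'<j\}$. The *arctic boundary* is $H_n(x)=n-i-j$, where $(i,j)$ is the last cell of $\mathcal Y_n^{\rm Az}$ with $i-j=x$.

**Theorem 3.1 (Airy process at the arctic boundary).** *Let $A_x,C_x\in[\kappa^{-1},\kappa]$ be arbitrary, and extend them to a Toda environment from $t=0$. Then*

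$$
\big(H_n(x)\big)_{|x|\le n}\overset{d}{=}\big(G((0,-n),(x,0))\big)_{|x|\le n}.\tag{3.1}
$$

*Hence $H_n$ has the Airy fluctuations of Corollary 2.2 wherever (2.5) holds. For stationary ergodic weights, almost surely, the limiting arctic boundary is $\ell$, and the Airy limit holds at every $\xi\in(\xi_-,\xi_+)$.*

In this statement the Toda equation places no restriction on the model. It serves only to compute the centring and the scales.

## 4. Transfer matrices and duality

### 4.1. Weyl solutions

We often suppress $t$ and write $x$ as a subscript. Set

$$
L(x,t)=\begin{pmatrix}0&wC_x\\1&w+A_{x+1}\end{pmatrix},\qquad V(x,t)=\begin{pmatrix}-A_x/w&C_x\\1/w&1\end{pmatrix}.
$$

Multiplying out shows that (2.1) is equivalent to $L(x,t)V(x+1,t)=V(x,t)L(x,t+1)$. We can therefore define matrices $M(z)$ by

$$
M(0,0)=I,\qquad M(x+1,t)=M(x,t)L(x,t),\qquad M(x,t+1)=M(x,t)V(x,t).
$$

Put $M(z_1,z_2)=M(z_1)^{-1}M(z_2)$. Since $\det L=-wC$ and $\det V=-(A+C)/w$, these matrices and their inverses are Laurent polynomials in $w$. A row vector $(e_{x-1},e_x)$ transported by $L$ and $V$ satisfies

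$$
e_x=(w+A_x)e_{x-1}+wC_{x-1}e_{x-2},\qquad \hat e_x=e_x+C_xe_{x-1}=\frac{e_{x+1}-A_{x+1}e_x}{w},\tag{4.1}
$$

where $\hat e$ is the solution at the next time.

**Lemma 4.1.** *In a $\kappa$-bounded environment, $K^{-1}\le A\le K$ and $C\le K$ on all of $\mathbb Z^2$, where $K=6\kappa^3$.*

*Proof.* At $t=0$, the recursion (2.3) preserves $[0,2\kappa]$ when $w=-1/K$, and preserves $[-2/K,0]$ when $w=-K$. By compactness it has bi-infinite solutions in these intervals. Taking $e_{x-1}/e_x=\rho_x$ gives a positive solution of (4.1) at $w=-1/K$, and a solution $e_x=(-1)^xf_x$ with $f>0$ at $w=-K$.

In the first case $\hat e$ is again positive, and $A_{x+1}e_x=e_{x+1}+\hat e_x/K>e_x/K$.

In the second case $K\hat f_x=f_{x+1}+A_{x+1}f_x>0$ and $\hat f_x=f_x-C_xf_{x-1}$. Hence $f_{x+1}>C_{x+1}f_x$, and

$$
Kf_x>K\hat f_x>(A_{x+1}+C_{x+1})f_x.
$$

Induction gives the bounds for $t\ge0$, and the reversal symmetry gives them for $t\le0$. ∎

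Define a second continued fraction, and a matrix, by

$$
\tilde\rho_x=\frac{wC_x}{w+A_{x+1}+\tilde\rho_{x+1}},\qquad W(z)=\begin{pmatrix}\rho&1\\1&-\tilde\rho\end{pmatrix}.
$$

**Lemma 4.2.** *There is $R=R(\kappa)$ such that $\rho$ and $\tilde\rho$ converge and are analytic in $\Omega=\mathbb C\setminus[-R,-1/R]$. On compact subsets of $\Omega$, the quantities $\rho^{\pm1}$, $(1+C\rho)^{\pm1}$ and $W^{\pm1}$ are bounded, uniformly in $z$ and in the environment. The relations (2.4) are consistent, and for some scalar $\tilde F$,*

$$
M(z_1,z_2)=W(z_1)^{-1}\begin{pmatrix}F&0\\0&\tilde F\end{pmatrix}W(z_2),\qquad F=\frac{\psi(z_2)}{\psi(z_1)}.\tag{4.2}
$$

*Finally, for $u$ in a compact subset of $\mathbb R$ there are $c_1,c_2>0$ such that the increment $\Delta S=S((x+d,t);u)-S((x,t);u)$, $d\ge1$, satisfies*

$$
|2\Delta S'|\le(1-c_1)d+c_2,\qquad c_1d-c_2\le\Delta S''\le c_2d.\tag{4.3}
$$

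*Proof.* Consider the truncated fractions, started from the value $0$. If $\arg w=\varphi\in[0,\pi)$, the recursions preserve $\arg\rho\in[-\varphi,0]$ and $\arg\tilde\rho\in[0,\varphi]$. A sum of numbers in a sector of opening $\varphi$ has modulus at least $\cos(\varphi/2)$ times the sum of their moduli. This gives all the stated bounds off the negative axis, including the lower bound for $|\det W|=|1+\rho\tilde\rho|$.

For $|w|\le1/R$, with $R$ large, induction gives $\rho=1/A+O(w)$ and $\tilde\rho=O(w)$. For $|w|\ge R$, the recursions are strict contractions of the discs $|\rho|\le1/(4K)$ and $|\tilde\rho|\le|w|/4$. There $\rho=w^{-1}+O(w^{-2})$ and $\tilde\rho=C+O(w^{-1})$. Vitali's theorem now gives convergence and the bounds throughout $\Omega$.

By the recursions, each row of $W(x,t)L(x,t)$ is a multiple of the same row of $W(x+1,t)$. The rows of $W(x,t)V(x,t)$ are

$$
\big((1-A\rho)/w,\ 1+C\rho\big),\qquad \big(-(A+\tilde\rho)/w,\ C-\tilde\rho\big).
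$$

By the compatibility of $L$ and $V$, the ratios of their entries solve the two recursions at time $t+1$. For large $w$ these solutions are $O(1/w)$ and $O(1)$, uniformly in $x$. By contraction they are $\rho(x,t+1)$ and $\tilde\rho(x,t+1)$. This proves (2.4) and (4.2).

For $M=M((x,t),(x+d,t))$ we have $F=M_{22}(1+\rho M_{12}/M_{22})$. Here $M_{12}/M_{22}$ is a truncation of $\tilde\rho$, and $1/M_{22}$ is a product of truncations of $\rho$. Thus the monic polynomial $M_{22}$ has no zero in $\Omega$, and

$$
\log F=\sum_{r=1}^d\log(w+\lambda_r)+O(1),\qquad\lambda_r\in[1/R,R].\tag{4.4}
$$

The error is analytic and locally bounded off the negative axis. Differentiating gives (4.3). ∎

### 4.2. The determinant

Let $\mathcal H=\mathbb C^2[w,w^{-1}]$, and call $w^k\mathbb C^2$ its level $k$. Let $P_j$ be the projection onto the levels $k\ge j$. To a cell and a time we attach the projection

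$$
\Pi_t(i,j)=M(i-j,t)\,P_j\,M(i-j,t)^{-1}.
$$

It differs from $P_0$ in finitely many matrix entries.

Write $\Pi^0=\Pi_t(i,j)$, $\Pi^-=\Pi_t(i-1,j)$, $\Pi^+=\Pi_t(i,j-1)$ and $\hat\Pi=\Pi_{t+1}(i,j)$. Conjugate all four by $M(x,t)$, where $x=i-j$, so that $\Pi^0=P_j$. Let $\mathbf e_1,\mathbf e_2$ be the standard basis, and put $\mathbf d_-=\mathbf e_2-A_x\mathbf e_1$ and $\mathbf d_+=\mathbf e_2+C_x\mathbf e_1$.

The images of level $k$ under $L(x-1,t)^{-1}$, $L(x,t)$ and $V(x,t)$ are spanned, respectively, by

$$
\{w^k\mathbf e_1,\ w^{k-1}\mathbf d_-\},\qquad\{w^k\mathbf e_2,\ w^{k+1}\mathbf d_+\},\qquad\{w^{k-1}\mathbf d_-,\ w^k\mathbf d_+\}.
$$

Therefore each of $\Pi^-,\Pi^+,\hat\Pi$ is $P_j$ plus a rank one projection in level $j-1$. This projection is onto $\mathbf d_-$ along $\mathbf e_1$ for $\Pi^-$, onto $\mathbf e_2$ along $\mathbf d_+$ for $\Pi^+$, and onto $\mathbf d_-$ along $\mathbf d_+$ for $\hat\Pi$. Since $\mathbf e_2=p\,\mathbf d_-+q\,\mathbf d_+$, we obtain

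$$
\hat\Pi=q(x,t)\,\Pi^0+p(x,t)\,\Pi^-\Pi^+,\qquad\operatorname{rank}(\Pi^-\Pi^+-\Pi^0)=1.\tag{4.5}
$$

The same description shows that

$$
\begin{gathered}
\operatorname{Ran}\Pi_t(i,j)\text{ depends only on }(j,t-i),\text{ and increases with }t-i,\\
\operatorname{Ker}\Pi_t(i,j)\text{ depends only on }(i,t-j),\text{ and decreases with }t-j,\\
\operatorname{tr}(\Pi_t(i,j)-P_0)=t-i-j.
\end{gathered}\tag{4.6}
$$

Write $\tau>\sigma$ if both coordinates of the cell $\tau=(i_\tau,j_\tau)$ exceed those of $\sigma$. Call a list of cells *ordered* if $i$ is non-decreasing and $j$ is non-increasing along it. Fix ordered *sources* $\sigma_1,\dots,\sigma_l$, and start the growth process from

$$
\mathcal Y(t_0)=\mathbb Z^2\setminus\bigcup_r\{\tau:\tau>\sigma_r\}.
$$

Define the height $h(x,t)=t-i-j$, where $(i,j)$ is the last cell of $\mathcal Y(t)$ on the diagonal $i-j=x$. The growth rule reads

$$
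h(x,t+1)=\max\{h(x-1,t),\ h(x+1,t),\ h(x,t)+\omega(x,t)\}.
$$

The passage time obeys the same recursion in its endpoint, if we set $G=t_2-t_1-|x_2-x_1|$ whenever this number is negative. Hence

$$
h(x,t)=\max_\sigma\big\{t_0-i_\sigma-j_\sigma+G\big((i_\sigma-j_\sigma,t_0),(x,t)\big)\big\}.\tag{4.7}
$$

Take ordered *targets* $\tau_1,\dots,\tau_m$ and a time $t\ge t_0$. Put $E_\sigma=\Pi_{t_0-1}(\sigma)$ and $E_\tau=I-\Pi_t(\tau)$. Draw an arrow from each source to every later source, and from each target to every later target. Also draw

$$
\sigma\to\tau\ \text{ if } i_\tau>i_\sigma,\qquad\tau\to\sigma\ \text{ if } j_\tau>j_\sigma .
$$

**Proposition 4.3 (Duality).** *With $\alpha,\beta$ running over all sources and targets,*

$$
\mathbb P\big(\tau_1,\dots,\tau_m\in\mathcal Y(t)\big)=\det\big(I+[\mathbf 1_{\alpha\to\beta}E_\alpha]\big)_{\bigoplus_\alpha\operatorname{Ran}E_\alpha}.\tag{4.8}
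$$

Outside a large finite window of levels, all the $\Pi$'s involved equal $P_0$, and the operator in (4.8) is unipotent. We restrict to such a window $\mathcal H_0$, so that the determinant is finite.

*Proof.* Call the determinant $\mathcal D_t$. We use induction on $t$.

*Step 1: unreachable targets.* Suppose that some pair satisfies

$$
\tau>\sigma,\qquad t-t_0<(i_\tau-i_\sigma)+(j_\tau-j_\sigma)-1.\tag{4.9}
$$

Then $\tau$ cannot be reached by time $t$, and we must show that $\mathcal D_t=0$. By (4.6), $\operatorname{rank}E_\sigma+\operatorname{rank}E_\tau>\dim\mathcal H_0$.

Let $\mathcal R$ consist of the sources after $\sigma$ and the targets after $\tau$. Seek a vector $(y_\alpha)$ supported on $\mathcal R\cup\{\sigma,\tau\}$, annihilated by the rows indexed by $\mathcal R$, and with $\sum_\alpha y_\alpha=0$. There are more unknowns than equations, so a non-zero solution exists. Every $\alpha\notin\mathcal R$ has an arrow to each element of $\mathcal R\cup\{\sigma,\tau\}$ other than itself. Its row therefore gives $E_\alpha\sum_\beta y_\beta=0$. So $\mathcal D_t=0$.

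*Step 2: the initial time.* Let $t=t_0$. If some $\tau>\sigma$, Step 1 applies. Otherwise all targets lie in $\mathcal Y(t_0)$. In that case $j$ never increases along an arrow, and it strictly decreases from a target to a source. So there is no cycle, and $\mathcal D_{t_0}=1$.

*Step 3: redundant targets.* Let $\tau,\tau'$ be consecutive targets. If they have the same $j$, then $E_\tau=E_\tau E_{\tau'}$ by (4.6). Subtracting $E_\tau$ times row $\tau'$ from row $\tau$ leaves only the identity block. So $\tau$ can be deleted.

If they have the same $i$, then $\operatorname{Ran}E_{\tau'}\subset\operatorname{Ran}E_\tau$. Subtracting the restriction of column $\tau$ from column $\tau'$ shows that $\tau'$ can be deleted. Neither deletion changes the event. We may thus assume that the targets are strictly ordered in both coordinates.

*Step 4: one time step.* Take strictly ordered targets at time $t+1$, to which Step 1 does not apply. If $\omega(i_\tau-j_\tau,t)=1$, then $\tau\in\mathcal Y(t+1)$ exactly when $\tau\in\mathcal Y(t)$. Otherwise, it holds exactly when $\tau^-=\tau-(1,0)$ and $\tau^+=\tau-(0,1)$ lie in $\mathcal Y(t)$. The targets are on distinct diagonals, so these choices are independent. Each resulting list is ordered. It remains to show that $\mathcal D_{t+1}$ is the corresponding average of $\mathcal D_t$.

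The determinant is unchanged if it is taken on $\bigoplus_\alpha\mathcal H_0$. In that form it is affine along any rank one variation of a single $E_\tau$. By (4.5), it is the average of the determinants in which each $E_\tau$ is independently replaced by $I-\Pi^0$, with probability $q$, or by $I-\Pi^-\Pi^+$, with probability $p$.

In the second case, $I-\Pi^-\Pi^+=E_{\tau^-}+E_{\tau^+}-E_{\tau^-}E_{\tau^+}$. By a Schur complement, we can split $\tau$ into two nodes $\tau^-\to\tau^+$, each inheriting the arrows of $\tau$.

Now return to $\bigoplus_\alpha\operatorname{Ran}E_\alpha$. The only surplus arrows are $\sigma\to\tau^-$ with $i_\tau-1=i_\sigma$, and $\tau^+\to\sigma$ with $j_\tau-1=j_\sigma$. In the first case,

$$
t-j_\tau\ge t_0-1-j_\sigma .
$$

This is clear if $j_\tau\le j_\sigma$, and otherwise follows from the failure of (4.9) at time $t+1$. Then (4.6) gives $E_\sigma E_{\tau^-}=0$. Symmetrically, $E_{\tau^+}E_\sigma=0$ in the second case. The surplus blocks vanish, which completes the induction. ∎

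### 4.3. Proof of (3.1)

Take the single source $(0,0)$, with $t_0=-n$ and $t=0$. By (4.7), it suffices to show that $\mathcal Y(0)$ and $\mathcal Y_n^{\rm Az}$ have the same law. Take strictly ordered targets $(i_r,j_r)\in[1,n]^2$, and put $\Pi_r=\Pi_0(i_r,j_r)$ and $P=\Pi_{-n-1}(0,0)$. Eliminating the targets in (4.8) gives the probability as

$$
\det(P\Pi_1\cdots\Pi_m)_{\operatorname{Ran}P}.\tag{4.10}
$$

Let $\langle i,j\rangle$ be $w^j$ times the second column of $M(i-j,0)$. Then (4.1) becomes

$$
\langle i,j\rangle=\langle i,j+1\rangle+A_{i-j}\langle i-1,j\rangle+C_{i-j-1}\langle i-1,j+1\rangle,\tag{4.11}
$$

which is the recursion for the paths of Section 3. It can also be solved for its last term. Starting from the two diagonals that define $\Pi_0(i,j)$, we get

$$
\begin{aligned}
\operatorname{Ran}\Pi_0(i,j)&=\operatorname{span}\{\langle i',j'\rangle:i'\ge i-1,\ j'\ge j\},\\
\operatorname{Ker}\Pi_0(i,j)&=\operatorname{span}\{\langle i',j'\rangle:i'<i,\ j'<j\}.
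\end{aligned}\tag{4.12}
$$

By (4.6), $\operatorname{Ran}P$ is spanned by the quadrant $\{i\ge n,\ j\ge0\}$, and $\operatorname{Ker}P$ by $\{i\le-1,\ j\le n\}$. Every $\Pi_r$ is the identity on the span $\mathcal Q$ of $\{i\ge n,\ j\ge n\}$. By (4.6) and (4.11), the vectors $\langle n,k\rangle$, $0\le k<n$, form a basis of $\operatorname{Ran}P/\mathcal Q$.

Expand $\langle n,k\rangle$ by (4.11), stopping at the row $j=n$ or the column $i=-1$. Modulo $\operatorname{Ker}P+\mathcal Q$, the result is $\sum_{0\le k'<n}Z_{k'k}\langle k',n\rangle$. Here $Z_{k'k}$ is the total weight of the paths from $(k',n)$ to $(n,k)$ that have no step along the row $j=n$.

Now apply $\Pi_m,\dots,\Pi_1$ in turn. Before applying $\Pi_r$, expand only the unstopped terms on diagonals $i-j>i_r-j_r$. Each term then lies in one of the two quadrants in (4.12), and $\Pi_r$ removes exactly the paths that enter $\{i<i_r,\ j<j_r\}$. Let $Z^*$ count the surviving paths. Then (4.10) equals $\det Z^*/\det Z$. By the Lindström–Gessel–Viennot lemma, this is the probability that $\mathcal Y_n^{\rm Az}$ contains all the targets. ∎

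## 5. Potential theory of the action

### 5.1. Limiting actions

Call an analytic function $\Phi$ on $\{|\operatorname{Im}u|<\pi\}$ *admissible with slopes $a,b$* if it has the following properties.

- It is real on $\mathbb R$, and $\operatorname{Im}\Phi$ is bounded.
- As functions of $w=e^u$, $\Phi-au$ is analytic at $\infty$ and $\Phi-bu$ is analytic at $0$.
- The function $|\operatorname{Re}\Phi(\log w)|$ extends to a subharmonic function $\Lambda$ on $\mathbb C\setminus\{0\}$.

Consider points $z_1,z_2=O(N)$ in $\kappa$-bounded environments, with $z_2-z_1=(\Delta x,\Delta t)$. Let $M=M(z_1,z_2)$, so that $\det M=\delta_Nw^{\Delta x-\Delta t}$ for a constant $\delta_N$. Computing along a path whose horizontal steps lie in row $0$ gives $\log|\delta_N|=O(N)$. Set

$$
\Phi_N(u)=\frac{S(z_2;u)-S(z_1;u)-\frac12\log|\delta_N|}{N},\qquad\Lambda_N(w)=\frac1N\log\frac{\|M\|}{|\det M|^{1/2}}.
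$$

**Lemma 5.1.** *Every subsequence has a further subsequence along which $\Phi_N$ converges locally uniformly to an admissible $\Phi$, with*

$$
a=\lim\frac{\Delta t+\Delta x}{2N},\qquad b=\lim\frac{\Delta t-\Delta x}{2N}.
$$

*Along it, $\Phi_N'\to\Phi'$ uniformly on $\mathbb R$, and $\Lambda_N\to\Lambda$ in $L^1_{\rm loc}(\mathbb C\setminus\{0\})$.*

*Proof.* The function $\log F$ is a sum of $O(N)$ terms $\pm\log\rho$ and $\pm\log(1+C\rho)$. The bounds and the expansions at $0$ and $\infty$ in the proof of Lemma 4.2 give compactness, the first two properties, and the uniform convergence of $\Phi_N'$. By (4.2), uniformly on compact sets off the negative axis,

$$
|F|=|\det M|^{1/2}e^{N\operatorname{Re}\Phi_N},\qquad|\tilde F|\asymp|\det M|^{1/2}e^{-N\operatorname{Re}\Phi_N}.\tag{5.1}
$$

So $\Lambda_N\to|\operatorname{Re}\Phi|$ there. The functions $\Lambda_N$ are subharmonic, non-negative and locally uniformly bounded on $\mathbb C\setminus\{0\}$. Hence they converge in $L^1_{\rm loc}$ to a subharmonic function. ∎

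The next proposition substitutes for the usual count of critical points on a spectral curve.

**Proposition 5.2 (One sign change).** *Let $\Phi$ be admissible. There is a finite signed measure $\nu$, without atoms and with compact support in $(0,\infty)$, such that*

$$
\Phi(u)=\mathrm{const}+bu+\int\log(e^u+\lambda)\,\nu(d\lambda).\tag{5.2}
$$

*The function $\theta=\operatorname{Im}\Phi$ is uniformly continuous on $0\le\operatorname{Im}u\le\pi$. Put $\theta_0=\min_r\theta(r+\mathrm i\pi)$.*

1. *If $a\ge0\ge b$, then $\nu\ge0$. If in addition $a>0$, then $\operatorname{Re}\Phi>0$.*
2. *If $a,b>0$, there is $\lambda_0$ with $\nu\le0$ on $(0,\lambda_0)$ and $\nu\ge0$ on $(\lambda_0,\infty)$. Moreover $\theta_0\ge0$, and $|\theta|\le\theta_0$ on the zero set of $\operatorname{Re}\Phi$.*
3. *If $\nu\ne0$ and $\Phi''(u_*)=0$ for a real $u_*$, then $ab>0$, the point $u_*$ is the only real zero of $\Phi''$, and $\Phi'''(u_*)$ is non-zero with the sign of $a$.*

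*Proof.* The function $\Lambda+|b|\log|w|$ is bounded near $0$, and equals $(|a|+|b|)\log|w|+O(1)$ near $\infty$. By the Riesz representation,

$$
\Lambda(w)=\mathrm{const}-|b|\log|w|+\int\log|w-\zeta|\,\mu(d\zeta),\qquad\mu(\mathbb C)=|a|+|b|.
$$

The measure $\mu$ is symmetric under conjugation. It has no atoms, because $\Lambda\ge0$. We bound its mass on and off the negative axis from below.

*Mass on the axis.* Write $w=e^{r+\mathrm i\varphi}$. Almost everywhere,

$$
|\partial_r\theta|=|\partial_\varphi\operatorname{Re}\Phi|=|\partial_\varphi\Lambda|\le\int J_\varphi(r,\zeta)\,\mu(d\zeta),
$$

where

$$
J_\varphi(r,\zeta)=\frac12\Big|\operatorname{Im}\Big(\frac w{w-\zeta}+\frac w{w-\bar\zeta}\Big)\Big| .
$$

The argument of $w-\zeta$ varies by at most $\pi$ along a ray, so $\int J_\varphi\,dr\le\pi$. As $\varphi\uparrow\pi$, the measure $J_\varphi\,dr$ tends to a point mass $\pi$ at $\log|\zeta|$ if $\zeta<0$. For every other $\zeta\ne0$ its total mass tends to zero.

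It follows that the boundary function of the bounded harmonic function $\theta$ has bounded variation. More precisely,

$$
\theta(r+\mathrm i\pi)=\pi b+\pi\nu\big((0,e^r]\big),\qquad|\nu|(B)\le\mu(-B)\ \text{ for }B\subset(0,\infty).\tag{5.3}
$$

Thus $\nu$ has no atoms, has compact support, and has total mass $a-b$. The imaginary parts of the two sides of (5.2) are bounded and have the same boundary values. This proves (5.2) and the continuity of $\theta$.

*Mass off the axis.* We may assume that $\Phi$ is not constant. The set $\mathcal Z=\{\operatorname{Re}\Phi=0\}$ is then a locally finite graph with analytic edges. Off the negative axis, $\mu=\Delta|\operatorname{Re}\Phi|/2\pi$ is the measure $|d\theta|/\pi$ along $\mathcal Z$. It gives positive mass to every subarc.

In case (1), $|a|+|b|=a-b\le\|\nu\|$, where $\|\nu\|$ is the total variation. By (5.3), equality holds and all of $\mu$ lies on the axis. So $\nu\ge0$ and $\mathcal Z$ is empty. This proves (1).

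In case (2), the boundary function (5.3) starts at $\pi b$, reaches $\theta_0$, and ends at $\pi a$. Hence

$$
\pi\mu\big((-\infty,0)\big)\ge\pi\|\nu\|\ge\pi(a+b)-2\theta_0.\tag{5.4}
$$

On the other hand, $\operatorname{Re}\Phi$ has opposite signs at the two ends of the strip. For each $\varphi<\pi$, the set $\mathcal Z$ therefore contains an arc crossing from $\mathbb R$ to $\mathbb R+\mathrm i\varphi$. At its lower end $\theta=0$. At its upper end $\theta\ge\theta_0\varphi/\pi$, by the minimum principle. Adding the mirror image and letting $\varphi\uparrow\pi$ gives

$$
\pi\mu\big(\mathbb C\setminus(-\infty,0)\big)\ge2\max(\theta_0,0).\tag{5.5}
$$

The left sides of (5.4) and (5.5) add up to $\pi(a+b)$. So $\theta_0\ge0$, and equality holds throughout. Equality in (5.4) says that the boundary function decreases to its minimum and then increases. This is the assertion about $\nu$.

Equality in (5.5) says that $\int|d\theta|=\theta_0$ over the upper half of $\mathcal Z$. In particular $|\theta|\le\theta_0$ on the crossing arcs, and their masses exhaust this integral as $\varphi\uparrow\pi$. A point of $\mathcal Z$ with $|\theta|>\theta_0$ would give a subarc of positive mass disjoint from all of them, which is impossible. This proves (2).

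For (3), write $\Phi''=\int w\lambda(w+\lambda)^{-2}\nu(d\lambda)$. If $ab\le0$, then (1) applied to $\pm\Phi$ shows that $\nu$ has one sign, so $\Phi''$ has no real zero. Hence $ab>0$, and after a change of sign we may assume $a,b>0$. By (2), for $w>0$,

$$
\frac{d}{dw}\Big[\frac{(w+\lambda_0)^2}{w}\,\Phi''\Big]=\int\frac{2\lambda(w+\lambda_0)(\lambda-\lambda_0)}{(w+\lambda)^3}\,\nu(d\lambda)>0 .
$$

This gives (3). ∎

### 5.2. The ergodic case

**Proposition 5.3.** *In the setting of Section 2.3, equation (2.6) has a unique solution $v\in L^\infty(\mathfrak n)$ of mean zero. It satisfies $|v|\le1$ and $v\not\equiv0$. Almost surely, whenever $z_N/N\to(\bar x,\bar t)\in\mathbb R^2$,*

$$
\frac{S'(z_N;u)}N\longrightarrow\frac{\bar t-\bar x}2+\int\frac{e^u}{e^u+\lambda}\,\big(\bar x-\bar t\,v(\lambda)\big)\,\mathfrak n(d\lambda),\tag{5.6}
$$

*uniformly on $\mathbb R$, and locally uniformly with all derivatives.*

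*Proof.* Apply the ergodic theorem, in both directions, to $\log C_x$ and to $\log\rho(x,0)$ for rational $w>0$. With (4.4), this shows that $\mathfrak n$ exists. It also shows that, for every $y\in\mathbb R$, the pair $(0,0),(\lfloor yN\rfloor,0)$ has limiting action $y\Phi_{\rm hor}$, where $\operatorname{Re}\Phi_{\rm hor}(\log w)=\gamma(w)$. By Proposition 5.2(1), $\gamma\ge0$. So $\mathfrak n$ has a locally bounded logarithmic potential, and no atoms.

Let $\Phi$ be a subsequential limiting action for the pair $(0,0),z_N$, with measure $\nu$. Moving the first point to $(\lfloor yN\rfloor,0)$ shows that $\Phi-y\Phi_{\rm hor}$ is admissible for every $y$. Its slopes have opposite signs when $|y-\bar x|>|\bar t|$. Proposition 5.2(1) therefore gives

$$
\nu=\vartheta\,\mathfrak n,\qquad|\vartheta-\bar x|\le|\bar t|.
$$

This settles the case $\bar t=0$. In general, (5.2) defines $U=\operatorname{Re}\Phi(\log w)$ at every $w\ne0$, as a difference of locally bounded subharmonic functions.

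For any such difference $f$, mollification gives $\Delta(f^2)=2f\Delta f+2|\nabla f|^2$. Apply this to $f=U-y\gamma$, and to the subharmonic function $\Lambda$ that equals $|f|$ almost everywhere. Since $f^2=\Lambda^2$ and $|\nabla f|=|\nabla\Lambda|$ almost everywhere, we get $f\Delta f=\Lambda\Delta\Lambda\ge0$. Thus, for $\mathfrak n$-almost every $\lambda$ and all rational $y$,

$$
\big(U(-\lambda)-y\gamma(-\lambda)\big)\big(\vartheta(\lambda)-y\big)\ge0 .
$$

Letting $y\to\vartheta(\lambda)$ from both sides gives $U(-\lambda)=\vartheta(\lambda)\gamma(-\lambda)$. With $\vartheta=\bar x-\bar tv$, this is (2.6). Also $\int v\,d\mathfrak n=0$, since $\nu$ has mass $\bar x$.

If $\phi$ is the difference of two solutions, then

$$
0\le\int\gamma(-\lambda)\phi(\lambda)^2\,\mathfrak n(d\lambda)=\iint\log|\lambda-\lambda'|\,\phi(\lambda)\phi(\lambda')\,\mathfrak n(d\lambda)\mathfrak n(d\lambda').
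$$

The right side is strictly negative for a non-zero signed measure of mass zero and finite energy [ST97, Lemma I.1.8]. So $\phi=0$. All subsequential limits therefore agree, and (5.6) follows from Lemma 5.1. Finally, $v\equiv0$ in (2.6) would force $\mathfrak n$ to be a point mass. ∎

## 6. Fluctuations and proofs of the main results

### 6.1. Contours through the spectrum

Let $\Phi$ be admissible, with $\Phi''(u_*)=0<\Phi'''(u_*)$ at a real point. Put $k_*=\Phi'(u_*)$. By Proposition 5.2(3), $a,b>0$, and on $\mathbb R$ the function $\Phi'$ strictly decreases from $b$ to $k_*$ and then strictly increases to $a$. For $k\in[k_*,a)$, let $u_k\ge u_*$ solve $\Phi'(u_k)=k$, and put $c_k=\Phi(u_k)-ku_k$.

**Lemma 6.1.** *For each $k\in[k_*,a)$ there is a point $u^\flat$, with $0<\operatorname{Im}u^\flat<\pi$, having the following properties.*

1. *An arc $\Gamma$ joins $u_k$ to $u^\flat$ in the upper half of the strip, and $\operatorname{Re}(\Phi-ku)<c_k$ on $\Gamma\setminus\{u_k\}$. If $k=k_*$, it leaves $u_*$ at angle $\pi/3$.*
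2. *The vertical segment from $w^\flat=e^{u^\flat}$ to $\overline{w^\flat}$ crosses the negative axis, and $\Lambda(w)-k\log|w|<c_k$ on it.*
3. *Some path joins $\overline{u^\flat}$ to $u^\flat$ in the open strip, with $\operatorname{Re}(-\Phi-ku)<c_k$ on it.*

*Proof.* Let $\theta_k=\theta-k\operatorname{Im}u$ on the upper half of the strip. The function $\theta_{k_*}$ is negative just above $u_*$. It is positive for large $|\operatorname{Re}u|$, because $k_*<\min(a,b)$. By the minimum principle, there is an arc $\Upsilon$, starting vertically from $u_*$ and ending at some $r_0+\mathrm i\pi$, with $\theta_{k_*}<0$ on $\Upsilon\setminus\{u_*\}$. Then also $\theta_k<0$ there. In particular, with $\theta_0$ as in Proposition 5.2,

$$
0\le\theta_0<\pi k .
$$

Follow the level set $\{\theta_k=0\}$ from $u_k$ in a direction of decreasing $\operatorname{Re}(\Phi-ku)$. Start at angle $\pi/3$ if $k=k_*$, and vertically otherwise. At any further critical point, continue along a descending edge.

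This simple path stays to the right of $\Upsilon$. It is bounded, since $\theta_k>0$ for large $\operatorname{Re}u$. It cannot return to $\mathbb R$, for it would then enclose a domain on whose boundary $\theta_k$ vanishes. As the level set is locally finite in the open strip, the path accumulates at a point $r_1+\mathrm i\pi$, with $r_1>r_0$ and $\theta(r_1+\mathrm i\pi)=\pi k$.

The boundary function of $\theta$ first decreases and then increases, and it is below $\pi k$ at $r_0$. So it is at least $\pi k$ on $[r_1,\infty)$. By uniform continuity, $\theta>\theta_0$ on a half-strip

$$
\{\operatorname{Re}u>r_1-\delta,\ \ \pi-\delta<\operatorname{Im}u<\pi\}.
$$

By Proposition 5.2(2), $\operatorname{Re}\Phi$ has no zero there. Since $a>0$, it is positive there.

Consequently $\mu$ is carried by the real axis near $-e^{r_1}$. In this neighbourhood, $\Lambda-k\log|w|$ is a Lipschitz function plus the potential of a positive measure on the axis. Such a potential decreases as one moves vertically towards the axis. On the tail of our path, $\operatorname{Re}(\Phi-ku)$ stays a fixed amount below $c_k$. Choosing $u^\flat$ on the path close enough to $r_1+\mathrm i\pi$ gives (1) and (2).

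On the horizontal ray to the right of $u^\flat$ we have $\operatorname{Re}\Phi>0$. Since $k>0$, on this ray

$$
\operatorname{Re}(-\Phi-ku)<-k\operatorname{Re}u^\flat<\operatorname{Re}\big(\Phi(u^\flat)-ku^\flat\big)<c_k .
$$

Join the ray to its mirror image by a vertical segment far to the right. This gives (3). ∎

### 6.2. Asymptotics of the coefficients

For $T>0$ let

$$
\mathbf S_{T,X}(\eta)=\frac1{2\pi\mathrm i}\int_{e^{-\mathrm i\pi/3}\infty}^{e^{\mathrm i\pi/3}\infty}e^{T\zeta^3/3+X\zeta^2+\eta\zeta}\,d\zeta .
$$

**Proposition 6.2.** *Let $z_1,z_2=O(N)$ and $u_N=O(1)$. Suppose that $X_N(z_2)-X_N(z_1)\to X$ and $T_N(z_2)-T_N(z_1)\to T>0$. Write*

$$
M(z_1,z_2)=\sum_nM_nw^n,\qquad M(z_1,z_2)^{-1}=\sum_nM_n^-w^{-n}.
$$

*Put $w_N=e^{u_N}$, $W_i=W(z_i;w_N)$, and $\eta_n=N^{-1/3}\big(\partial_u\log F|_{u_N}-n\big)$. If $\eta_n\to\eta$, then*

$$
\begin{aligned}
N^{1/3}\frac{w_N^{\,n}}{F(w_N)}\,W_1M_nW_2^{-1}&\to\mathbf S_{T,X}(\eta)\begin{pmatrix}1&0\\0&0\end{pmatrix},\\
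N^{1/3}\frac{F(w_N)}{w_N^{\,n}}\,W_2M_n^-W_1^{-1}&\to\mathbf S_{T,-X}(\eta)\begin{pmatrix}1&0\\0&0\end{pmatrix}.
\end{aligned}
$$

*For $\eta_n$ bounded above, the left sides are uniformly $O(e^{\eta_n}+e^{-cN})$ for some $c>0$. They vanish unless $n=O(N)$.*

*Proof.* It suffices to argue along subsequences on which $u_N\to u_*$ and Lemma 5.1 applies. Then $\Phi''(u_*)=0$ and $\Phi'''(u_*)=2T$. Put $k=n/N+(\Delta t-\Delta x)/(2N)$, so that $\eta_n=N^{2/3}(\Phi_N'(u_N)-k)$.

At infinity, $F=O(w^{\Delta x})$ and $\tilde F=O(w^{-\Delta t})$. Since $a>0$, we have $M_n=0$ for $n>\Delta x$. Only the range $k_*-o(1)\le k\le a+o(1)$ is therefore relevant.

Write $M_n=\frac1{2\pi\mathrm i}\oint Mw^{-n-1}dw$. Use the contour formed by $e^\Gamma$, its mirror image, and the segment of Lemma 6.1(2). Away from the segment, split $M$ by (4.2) into the term containing $F$ and the term containing $\tilde F$. The second term is analytic off the negative axis, so we move its contour to the path of Lemma 6.1(3). On the segment we leave $M$ unsplit.

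By (5.1), after division by $|\delta_N|^{1/2}$, the three integrands have exponential rates

$$
\operatorname{Re}(\Phi_N-ku),\qquad\operatorname{Re}(-\Phi_N-ku),\qquad\Lambda_N-k\log|w| .
$$

The first two converge uniformly on their contours. For the third we use Hartogs' lemma [Hö90, Theorem 4.1.9]: if subharmonic functions converge in $L^1_{\rm loc}$, the upper limit of their maxima on a compact set is at most the maximum of the subharmonic limit. Hence all the strict inequalities of Lemma 6.1 persist for large $N$, outside any fixed neighbourhood of $u_k$ on $\Gamma$. They also persist for nearby $k$, with the same contours. The normalising factor $F(w_N)w_N^{-n}$ has rate $\Phi(u_*)-ku_*+o(1)$.

For $k\in(k_*,a)$ we have $c_k<\Phi(u_*)-ku_*$, so the normalised coefficient is exponentially small. For $k$ near $a$, integrate instead over a large circle, and use

$$
\lim_{u\to+\infty}(\Phi(u)-au)<\Phi(u_*)-au_* .
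$$

By compactness, for each $\delta>0$ we obtain a uniform bound $O(e^{-cN})$ for $k\ge k_*+\delta$.

For $|k-k_*|\le\delta$, use the contours for $k_*$. Replace the beginning of $\Gamma$ by a segment of small length $\epsilon$, starting from $u_N+N^{-1/3}$ at angle $\pi/3$, and reconnect it to $\Gamma$ inside the same valley. If $\delta$ is small compared with $\epsilon$, everything except this segment and its mirror image contributes $O(e^{-cN})$.

On these two segments set $u=u_N+N^{-1/3}\zeta$. The normalised exponent is

$$
(T+o(1))\frac{\zeta^3}3+(X+o(1))\zeta^2+\eta_n\zeta+O(N^{-1/3}|\zeta|^4),
$$

and the matrix prefactor is bounded and tends to $\operatorname{diag}(1,0)$. For small $\epsilon$, the cubic term dominates the error. Since $\operatorname{Re}\zeta\ge1$, the integrand is $O(e^{\eta_n-c|\zeta|^3})$ when $\eta_n$ is bounded above. Dominated convergence gives the first limit and its bound.

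For the second limit, apply the same argument to $M(1/w)^{-1}$. The roles of $\Phi(u)$ and $\Lambda(w)$ are then played by $-\Phi(-u)$ and $\Lambda(1/w)$. This exchanges $a$ with $b$, and replaces $X$ by $-X$. ∎

### 6.3. Convergence to the KPZ fixed point

Fix $X_1<\dots<X_l$, $\hat X_1<\dots<\hat X_m$, times $T<\hat T$, and real numbers $f_r,g_s$. Let $\mathbf N$ be the strictly upper triangular block operator on $\bigoplus_rL^2(-\infty,f_r)$ with blocks $e^{(X_{r'}-X_r)\partial^2}$, $r<r'$. Define $\hat{\mathbf N}$ on $\bigoplus_sL^2(g_s,\infty)$ in the same way from the $\hat X_s$. Between these spaces define

$$
\mathbf B_{rs}(\eta,\hat\eta)=\mathbf S_{\hat T-T,\,\hat X_s-X_r}(\eta-\hat\eta),\qquad\hat{\mathbf B}_{sr}(\hat\eta,\eta)=\mathbf S_{\hat T-T,\,X_r-\hat X_s}(\eta-\hat\eta).
$$

The transition probabilities of the KPZ fixed point [MQR21], together with its variational description [NQR20b], give

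$$
\mathbb P\big(f_r+\mathcal L(X_r,T;\hat X_s,\hat T)\le g_s\ \text{for all }r,s\big)=\det\big(I-(I+\hat{\mathbf N})^{-1}\hat{\mathbf B}(I+\mathbf N)^{-1}\mathbf B\big).\tag{6.1}
$$

This is the extended kernel formula for finitely many narrow wedges. The finite series $(I+\mathbf N)^{-1}$ is the inclusion–exclusion expansion of the hitting operator, and we have factored out the unipotent operator $I+\hat{\mathbf N}$.

**Proposition 6.3.** *Let $u_N=O(1)$. Let $z_1,\dots,z_l=O(N)$ lie in one row and $\hat z_1,\dots,\hat z_m=O(N)$ in another. Suppose that their coordinates $(X_N,T_N)$ tend to $(X_r,T)$ and $(\hat X_s,\hat T)$. Then*

$$
\mathbb P\big(f_r+\mathcal L_N(z_r,\hat z_s)\le g_s\ \text{for all }r,s\big)
$$

*converges to (6.1).*

*Proof.* Again we pass to subsequences. For $z_r=(x,t)$, choose a source $(i,j)$ with $i-j=x$ and

$$
t-i-j=2S'(z_r;u_N)+2N^{1/3}f_r+O(1).
$$

Choose targets in the same way from $\hat z_s$ and $g_s$. The rounding is harmless, by monotonicity and the continuity of (6.1) in $g$.

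By (4.3), the points in each row are in increasing order, with gaps of order $N^{2/3}$, and both lists of cells are ordered. For a source and a target, Proposition 5.2(3) gives $a,b>0$, and

$$
i_\tau-i_\sigma=(a-k_*)N+o(N),\qquad j_\tau-j_\sigma=(b-k_*)N+o(N).
$$

So $\tau>\sigma$ for all pairs. By (4.7), (4.8) and a Schur complement, the probability equals

$$
\det\big(I-(I+\hat{\mathcal N})^{-1}\hat{\mathcal B}(I+\mathcal N)^{-1}\mathcal B\big).
$$

Here $\mathcal N$, $\hat{\mathcal N}$, $\mathcal B$ and $\hat{\mathcal B}$ collect the blocks $\sigma\to\sigma'$, $\tau\to\tau'$, $\sigma\to\tau$ and $\tau\to\sigma$, respectively.

Attach to each node its lattice point $z$, taken one time step earlier for a source. This shift does not affect the limits of the coordinates. Conjugating by $M(z)$ identifies $\operatorname{Ran}E_\sigma$ with the levels $k\ge j_\sigma$, and $\operatorname{Ran}E_\tau$ with the levels $k<j_\tau$. The block $\alpha\to\beta$ becomes a compression of multiplication by $M(z_\alpha,z_\beta)$.

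Conjugate level $k$ further by $w_N^k\psi(z;w_N)W(z;w_N)$, and place it at

$$
\eta=-N^{-1/3}\big(\partial_u\log\psi(z)|_{u_N}+k\big).
$$

Identify sequences isometrically with step functions of mesh $N^{-1/3}$. The cut-offs then converge to $\eta\le f_r$ and $\eta>g_s$.

By Proposition 6.2, $\mathcal B$ and $\hat{\mathcal B}$ converge in Hilbert–Schmidt norm to $\mathbf B$ and $\hat{\mathbf B}$, acting on the first component of $\mathbb C^2$.

The blocks of $\mathcal N$ and $\hat{\mathcal N}$ are compressions of convolution operators, with symbols

$$
F(w_N)^{-1}\,W(z_\alpha;w_N)\,M(z_\alpha,z_\beta;w)\,W(z_\beta;w_N)^{-1},\qquad|w|=w_N .
$$

Here $M$ is a product of matrices $L$, so it has non-negative coefficients. Its entries on the circle are bounded by their values at $w_N$. These are $O(F(w_N))$, because $(\rho(z_\alpha),1)M=F\cdot(\rho(z_\beta),1)$. The blocks are thus uniformly bounded.

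At $w=w_N\exp(\mathrm iyN^{-1/3})$, use (4.2) and Taylor's formula, recalling that the two points are $O(N^{2/3})$ apart. After removing the linear phase, which is absorbed in the choice of $\eta$, the first column of the symbol tends to $(e^{-(X_\beta-X_\alpha)y^2},0)^{\mathsf T}$. So $\mathcal N$ and $\hat{\mathcal N}$ converge strongly to $\mathbf N$ and $\hat{\mathbf N}$ on vectors with zero second component.

Both operators are nilpotent of bounded order. Hence $(I+\mathcal N)^{-1}\mathcal B$ and $(I+\hat{\mathcal N})^{-1}\hat{\mathcal B}$ converge in Hilbert–Schmidt norm. Their product converges in trace norm, and the determinants converge. ∎

### 6.4. Proofs of Theorems 2.1, 2.3 and 3.1

*Proof of Theorem 2.1.* We use [DZ24, Theorem 1.2 and the remark following it]. Let $Q\subset\mathbb R$ be a countable dense subgroup. Consider random operators $\mathcal K_{T_1,T_2}$, for $T_1\le T_2$ in $Q\cap I$, acting on finite combinations of narrow wedges with positions and heights in $Q$. Suppose that:

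- each $\mathcal K_{T_1,T_2}f$ has the law of the KPZ fixed point started from $f$, at time $T_2-T_1$;
- operators on disjoint time intervals are independent;
- $g\le\mathcal K_{T_1,T_2}f$ implies $\mathcal K_{T_2,T_3}g\le\mathcal K_{T_1,T_3}f$;
- the operators commute with the addition of constants.

Then there is a directed landscape $\mathcal L$ such that $\mathcal K_{T_1,T_2}f=\sup_X\{f(X)+\mathcal L(X,T_1;\cdot,T_2)\}$.

Choose $Q$ to contain the finitely many coordinates of interest. By Proposition 6.3, the rescaled passage times indexed by $Q$ are tight. Let $\mathcal M$ be a subsequential limit. By the same proposition, $\mathcal M$ extends continuously in its terminal space variable, and the operators

$$
\mathcal K_{T_1,T_2}f=\max_X\{f(X)+\mathcal M(X,T_1;\cdot,T_2)\},\qquad\mathcal K_{T,T}f=f,
$$

have the first property. The fourth is immediate.

For $T_1<T_2$, Proposition 5.2(3) gives $a,b>0$. So for large $N$ the lattice times are in the same order, and the points can be joined by paths. Disjoint time intervals use disjoint sets of weights, which gives the second property. Concatenation of paths and additivity of the centring give the reverse triangle inequality for $\mathcal M$, and hence the third property. Thus $\mathcal M$ has the law of $\mathcal L$. ∎

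*Proof of Corollary 2.2.* Any subsequential limiting action for the pair $o_N,z_N$ has $a,b\ge0$. By (2.5), it satisfies $\inf\Phi'\le\min(a,b)-\varepsilon/2$. So $\nu\ne0$, and the infimum is attained at a real point $u_*$. By Proposition 5.2(3), this point is unique and $\Phi'''(u_*)>0$.

Uniform convergence of $\Phi_N'$ gives $u_N\to u_*$ and $\chi_N^3/N\to\Phi'''(u_*)/2$. By (4.3), the other points $z$ lie within $O(N^{2/3})$ of $z_N$, so they have the same limit of $T_N$. Now apply Proposition 6.3 with the single source $o_N$, and use the scale invariance of $\mathcal L$. ∎

*Proof of Theorem 2.3.* Proposition 5.3 gives the existence and uniqueness of $v$. For either choice of $o_N$, it also gives

$$
\frac{S_N'(z_N;u)}N\to\Phi_\xi'(u):=\frac{1-\xi}2+\int\frac{e^u}{e^u+\lambda}\,(\xi-v(\lambda))\,\mathfrak n(d\lambda),
$$

uniformly in $u$. Hence $g_N/N\to2\inf\Phi_\xi'=\ell(\xi)$.

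Letting $u\to\pm\infty$ gives $\ell(\xi)\le1-|\xi|$. Equality holds at $\xi=\pm1$, since $|v|\le1$. The function $\ell$ is continuous, $\ell(\xi)+\xi$ is non-decreasing, and $\ell(\xi)-\xi$ is non-increasing. At $\xi=0$, the measure $\nu=-v\,\mathfrak n$ is non-zero and has mass zero. By Proposition 5.2(2), it is first negative and then positive, so $\ell(0)<1$. This proves the assertion about $(\xi_-,\xi_+)$.

Statement (2) now follows from Corollary 2.2 and its proof. It implies (1) for $\xi\in(\xi_-,\xi_+)$. For the remaining $\xi$, use that $G$ is $1$-Lipschitz in the position of its endpoint, that $G\le N-|x_N|$, and that $\ell(\xi_\pm)=1-|\xi_\pm|$.

For (3), fix $u$, and let $\xi$ solve the linear equation $\Phi_\xi''(u)=0$. The measure $(\xi-v)\mathfrak n$ is non-zero, so Proposition 5.2(3) gives $\Phi_\xi'''(u)>0$. Take the row at time distance $\lfloor2TN/\Phi_\xi'''(u)\rfloor$ from $o_N$. In it choose, by (4.3), a point with $X_N\to X$. By (5.6), this point lies asymptotically on the line of velocity $\xi$ through $o_N$, and $T_N\to T$. ∎

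*Proof of Theorem 3.1.* The identity (3.1) was proved in Section 4.3. The other statements are Corollary 2.2 and Theorem 2.3 with $N=n$ and $o_N=(0,-n)$. ∎
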